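\documentclass{amsart}
\usepackage{amssymb}

\title{The pentagon equation defines the pro-finite Grothendieck-Teichm\"uller group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\hZ}{\widehat{\mathbf Z}}
\newcommand{\hF}{\widehat F_2}
\newcommand{\hK}{\widehat K_4}
\newcommand{\GT}{\widehat{GT}}
\newcommand{\GTm}{\underline{\widehat{GT}}}
\newcommand{\mat}[2]{\langle #1\mid #2\rangle}

\begin{document}
\begin{abstract}
We prove that Drinfel'd's pentagon equation implies his two hexagon equations
in the pro-finite context, which settles a question of Furusho.
It also implies the invertibility condition,
so the pro-finite Grothendieck-Teichm\"uller monoid is a group.
\end{abstract}
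\maketitle

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}
The Grothendieck-Teichm\"uller group of Drinfel'd \cite{Dr} consists of pairs
$(\lambda,f)$ subject to one pentagon equation, two hexagon equations and an
invertibility condition. It comes in pro-unipotent, pro-$l$ and pro-finite
versions, and the last one contains the absolute Galois group of $\Q$
\cite{Ih90}. Furusho \cite{F10} discovered that in the pro-unipotent version
the hexagon equations follow from the pentagon equation, with $\lambda$ in a
quadratic extension of the ground field. He deduced pro-$l$ and pro-nilpotent
statements, in which such an extension is again allowed, and he asked about the
pro-finite case \cite[Question 14]{F10}. Our first theorem settles that case.

We use the following notation. Let $\mathcal C$ be a class of finite groups which
contains a non-trivial group and is closed under subgroups, quotients and
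extensions. The main example is the class of all finite groups; finite solvable
groups and finite $l$-groups are others. A hat denotes pro-$\mathcal C$
completion. Thus $\hZ=\prod_{p\in\Sigma}\Z_p$, where $\Sigma$ is the set of
primes $p$ with $\Z/p\in\mathcal C$. Let $F_2$ be the free group on $x$ and $y$.
For $f\in\hF$ and elements $u,v$ of a pro-$\mathcal C$ group, $f(u,v)$ is the
image of $f$ under $x\mapsto u$, $y\mapsto v$. We put $(u,v)=uvu^{-1}v^{-1}$,
and commutator subgroups are understood to be closed. For $f\in[\hF,\hF]$ we
define $c_2(f)\in\hZ$ by $f\equiv(x,y)^{c_2(f)}$ modulo $[\hF,[\hF,\hF]]$.
Finally $K_4$ is the pure braid group on four strings, with generators
$x_{ij}=(\sigma_{j-1}\cdots\sigma_{i+1})\sigma_i^2
(\sigma_{j-1}\cdots\sigma_{i+1})^{-1}$ for $1\leqslant i<j\leqslant4$.

\begin{thm}\label{main}
Let $f$ be any element of $\hF$ for which the pentagon equation
\begin{equation}\label{GT5}
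f(x_{12},x_{23}x_{24})f(x_{13}x_{23},x_{34})=
f(x_{23},x_{34})f(x_{12}x_{13},x_{24}x_{34})f(x_{12},x_{23})
\end{equation}
holds in $\hK$. Then $f\in[\hF,\hF]$, and there is a unit
$\lambda\in\hZ^\times$ for which the hexagon equations
\begin{equation}\label{GT3}
f(z,x)z^mf(y,z)y^mf(x,y)x^m=1
\qquad\bigl(xyz=1,\ m=\tfrac{\lambda-1}{2}\bigr),
\end{equation}
\begin{equation}\label{GT2}
f(x,y)f(y,x)=1
\end{equation}
hold in $\hF$. The elements of $1+2\hZ$ for which \eqref{GT3} holds are exactly
$\lambda$ and $-\lambda$, and $\lambda^2=24c_2(f)+1$.
\end{thm}

Furusho's question assumes that $24c_2(f)+1$ has a square root in $\hZ$ and asks
whether that root satisfies \eqref{GT3}. By the theorem the assumption is
automatic. The root cannot be chosen arbitrarily, however: the sign of a square
root in $\hZ$ can be changed at each prime separately, and exactly two of the
roots satisfy \eqref{GT3}. The theorem gives something new in the pro-$l$ case as
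well. It was suggested in \cite[\S3]{F10} that $(24c_2(f)+1)^{1/2}$ might fail to
lie in $\Z_l^\times$, and we see that this never happens.

In the pro-finite and pro-$l$ cases, the pairs
$(\lambda,f)\in(1+2\hZ)\times\hF$ satisfying \eqref{GT5}, \eqref{GT3} and
\eqref{GT2} form a monoid $\GTm$ under
\begin{equation}\label{product}
(\lambda_1,f_1)\circ(\lambda_2,f_2)=
\bigl(\lambda_1\lambda_2,\ f_1(f_2x^{\lambda_2}f_2^{-1},y^{\lambda_2})f_2\bigr),
\end{equation}
and $\GT$ is by definition its group of invertible elements
(\cite[\S4]{Dr}; for a recent account see \cite[Definition 4.5]{BR}).
Our second theorem removes the invertibility condition too.

\begin{thm}\label{group}
For $f$ and $\lambda$ as in Theorem \ref{main}, the endomorphism
$x\mapsto x^\lambda$, $y\mapsto f^{-1}y^\lambda f$ of $\hF$ is an automorphism.
In the pro-finite and pro-$l$ cases we have $\GTm=\GT$, and
$(\lambda,f)\mapsto f$ is a two-to-one map from $\GT$ onto the set of all
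solutions of \eqref{GT5} in $\hF$.
\end{thm}

The proof in \cite{F10} and its simplification by Bar-Natan and Dancso \cite{BD}
reduce to a Lie algebra by induction on the degree, so they see only nilpotent
quotients. The recent solution of the Deligne-Drinfel'd conjecture (see \cite{W})
likewise concerns the Lie algebra. The pro-finite problem is recorded as open in
\cite{F12}. Dolgushev, Le and Lorenz \cite[\S4.3]{DLL} tested the implication
inside individual finite quotients of $K_4$ and found that it often fails there.
We know of no earlier proof of it for a class $\mathcal C$ other than that of
$l$-groups.

We use no induction. Instead we evaluate \eqref{GT5} in two representations of
$K_4$ by triangular $3\times3$ matrices over the completed group ring of $\hF$.
This gives two quadratic identities for the Fox derivatives of $f$. Their values
at roots of unity lead to the addition law of the cotangent, which produces
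$\lambda$. Eliminating the Fox derivatives then leaves a linear relation among
four elements of $\hF$, and \eqref{GT3} can be read off from it.

Several ingredients have predecessors. Three-dimensional representations of this
braid group over group rings are used by Enriquez and Furusho \cite{EF},
following Deligne and Terasoma, to derive the double shuffle relations; see also
Markarian's homological pentagon equation \cite{M}. Lemma \ref{first} is a
non-linear pro-finite counterpart of the harmonic antipode relation for Lie
series studied by Ren \cite{R}. Equation \eqref{coaction} is a counterpart of the
reduced coaction equation of Alekseev, Naef and Ren \cite{ANR} and Howarth and
Ren \cite{HR}. Lemma \ref{universal} is an algebraic form of the relation between
Turaev's intersection and self-intersection of loops (see \cite{MT} for the
underlying Fox pairings). The abelianization of our element $P$ is, up to
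normalization, the beta function of Anderson and Ihara \cite{A,Ih99}, and Lemma
\ref{lambda} corresponds to its reflection formula. In those works $\lambda$ is
given in advance, whereas here it has to be constructed.

In \S\ref{identities} we establish the two identities. Theorem \ref{main} is
proved in \S\ref{proof of main}. In \S\ref{proof of group} we prove Theorem
\ref{group} and give consequences for pro-$l$ groups, pro-nilpotent groups and
finite quotients.

\section{Two identities in the group ring}\label{identities}
In this section and the next, $f\in\hF$ is a fixed solution of \eqref{GT5}.
We begin by putting the equation in a form that is easy to evaluate.

\begin{lem}\label{five}
The element $f$ lies in $[\hF,\hF]$ and satisfies \eqref{GT2}.
If elements $a_1,\dots,a_5$ of a pro-$\mathcal C$ group $G$ satisfy
\begin{gather}
(a_1,a_3)=(a_1,a_4)=(a_2,a_4)=(a_2,a_5)=(a_3,a_5)=1,\label{rel1}\\
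a_3\cdot a_4a_5a_2^{-1}\cdot a_1=a_1\cdot a_5a_4a_2^{-1}\cdot a_3,\label{rel2}
\end{gather}
then
\begin{equation}\label{pent}
f(a_1,a_5)f(a_4,a_3)=f(a_2,a_3)f(a_4,a_5)f(a_1,a_2).
\end{equation}
\end{lem}

\begin{proof}
Let $x^ay^b$ be the abelianization of $f$. Comparing the exponents of $x_{12}$
and of $x_{34}$ in the abelianization of \eqref{GT5} gives $a=2a$ and $b=2b$.
Hence $f\in[\hF,\hF]$. In particular $f(u,1)=f(1,u)=1$, and
\begin{equation}\label{central}
f(uc,v)=f(u,vc)=f(u,v)\quad\text{if $c$ commutes with $u$ and $v$.}
\end{equation}

Let $\Gamma$ be the abstract group with generators
$x_{12},x_{13},x_{23},x_{24},x_{34}$ and the following relations:
\begin{enumerate}
\item[(i)] $x_{12}x_{13}x_{23}$ commutes with $x_{12}$ and $x_{23}$;
\item[(ii)] $x_{23}x_{24}x_{34}$ commutes with $x_{23}$ and $x_{34}$;
\item[(iii)] $x_{12}$ commutes with $x_{34}$;
\item[(iv)] $x_{13}$ commutes with $x_{23}x_{24}x_{23}^{-1}$.
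\end{enumerate}
These hold in $K_4$: the products in (i) and (ii) are full twists on three
strings, and (iv) is the conjugate of (iii) by $\sigma_2$.
By (i) and (iii), $x_{12}$ normalizes $\langle x_{13},x_{23}\rangle$ and commutes
with $x_{34}$. By (ii) and (iv), $x_{24}$ normalizes
$\langle x_{23},x_{34}\rangle$ and commutes with $x_{23}^{-1}x_{13}x_{23}$.
So $\langle x_{13},x_{23},x_{34}\rangle$ is normal in $\Gamma$, and
$\Gamma=\langle x_{13},x_{23},x_{34}\rangle\langle x_{12},x_{24}\rangle$.
On the other hand, forgetting the third string shows that $K_4$ modulo its center
is the semidirect product of the free group on $x_{13},x_{23},x_{34}$ and the
free group on $x_{12},x_{24}$. Therefore $\Gamma$ maps isomorphically onto $K_4$
modulo its center.

In terms of the generators
$$
a_1=x_{12},\quad a_2=x_{23},\quad a_3=x_{34},\quad
a_4=x_{12}x_{13}x_{23},\quad a_5=x_{23}x_{24}x_{34}
$$
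of $\Gamma$, relations (i)--(iii) are \eqref{rel1}. Relation (iv) says that
$a_1^{-1}a_4a_2^{-1}$ commutes with $a_5a_3^{-1}a_2^{-1}$, which is equivalent to
\eqref{rel2} in the presence of \eqref{rel1}. Thus the given elements of $G$
define a continuous homomorphism $\hK\to G$. It takes \eqref{GT5} to
$$
f(a_1,a_5a_3^{-1})f(a_1^{-1}a_4,a_3)=
f(a_2,a_3)f(a_4a_2^{-1},a_2^{-1}a_5)f(a_1,a_2),
$$
which is \eqref{pent} by \eqref{central}.
The choice $a_1=a_3=x$, $a_2=y$, $a_4=a_5=1$ gives \eqref{GT2}.
\end{proof}

Fix a prime $l\in\Sigma$, and write $\nu_l\in\Z_l$ for the $l$-component of
$\nu\in\hZ$. Let $\Lambda=\Z_l[[\hF]]$ be the completed group ring.\footnote{Only
the coefficients are $l$-adic. The whole group $\hF$ embeds in $\Lambda^\times$,
and its elements are linearly independent over $\Z_l$.}
We denote by $\Phi\mapsto\overline\Phi$ the continuous anti-automorphism of
$\Lambda$ which inverts group elements. The notation $\Phi(u,v)$ extends to
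$\Phi\in\Lambda$ by linearity and continuity. Let $\Lambda_1=\Z_l[[t^{\hZ}]]$ be
the analogous ring in one variable $t$.

For $u,v\in\hF$ and $p,q,r\in\Lambda$ put
$$
\mat{u,v}{p,q,r}=\begin{pmatrix}u&p&r\\0&1&q\\0&0&v\end{pmatrix},
\qquad E(r)=\mat{1,1}{0,0,r}.
$$
We call $r$ the \emph{corner} of the matrix. The product is
$$
\mat{u,v}{p,q,r}\mat{u',v'}{p',q',r'}
=\mat{uu',vv'}{p+up',\ qv'+q',\ ur'+pq'+rv'}.
$$
These matrices form an extension of $\hF\times\hF$ by a pro-$l$ group. This is a
pro-$\mathcal C$ group, so Lemma \ref{five} applies to it.

The Fox derivatives $A,B,C\colon\hF\to\Lambda$ are the unique continuous maps with
\begin{gather*}
A_{gh}=A_g+gA_h,\qquad B_{gh}=B_g+gB_h,\qquad C_{gh}=C_gh+C_h,\\
A_x=B_y=C_x=1,\qquad A_y=B_x=C_y=0.
\end{gather*}
They exist because they occur as entries of homomorphisms from $\hF$ to the above
matrix group. For every $g\in\hF$ we have
\begin{gather}
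g-1=A_g(x-1)+B_g(y-1),\quad C_g=x^{-1}\overline{A_g}\,g,\quad
B_g(y,x)=A_{g(y,x)},\label{fox}\\
g\bigl(\mat{u,1}{0,0,0},\mat{v,1}{p,0,r}\bigr)
=\mat{g(u,v),1}{B_g(u,v)p,\,0,\,B_g(u,v)r},\label{ev1}\\
g\bigl(\mat{1,u}{0,q,r},\mat{1,v}{0,0,0}\bigr)
=\mat{1,g(u,v)}{0,\,qC_g(u,v),\,rC_g(u,v)}.\label{ev2}
\end{gather}
Indeed, in each formula the two sides obey the same product rule in $g$ and agree
at $x$ and $y$. Put
\begin{align*}
P_g&=1+B_g(y-1)=g-A_g(x-1),& P'_g&=1+(y-1)B_g,\\
Q_g&=1+(x-1)C_g,& Q'_g&=1+C_g(x-1).
\end{align*}
The definitions and \eqref{fox} give
\begin{equation}\label{PQ}
(1-y)P_g=P'_g(1-y),\qquad Q_g(1-x)=(1-x)Q'_g,\qquad Q_g=\overline{P_g}\,g.
\end{equation}
We drop the subscript when $g=f$. Since $f(y,x)=f^{-1}$, we also have
\begin{equation}\label{sym}
B(y,x)=-f^{-1}A,\qquad P(y,x)=f^{-1}P,\qquad Q(y,x)=Qf^{-1}.
\end{equation}
From now on $w=(yx)^{-1}$.

\begin{lem}\label{first}
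There is $H\in\Lambda_1$ with $H(1)=1$ such that
\begin{equation}\label{I}
P'(x,y)Q(y,w)=P(x,y)Q'(y,w)=H(y).
\end{equation}
\end{lem}

\begin{proof}
Take
\begin{gather*}
a_1=\mat{x,1}{0,0,0},\quad a_2=\mat{y,y}{1,1-y,1},\quad a_3=\mat{1,w}{0,0,0},\\
a_4=\mat{1,y}{0,1-y,0},\quad a_5=\mat{y,1}{1,0,0}.
\end{gather*}
Clearly $(a_1,a_3)=(a_1,a_4)=(a_3,a_5)=1$. The product rule gives
\begin{gather*}
a_2a_4=a_4a_2=\mat{y,y^2}{1,1-y^2,1},\qquad
a_2a_5=a_5a_2=\mat{y^2,y}{1+y,1-y,1},\\
a_4a_5=E(-y^{-1})a_2,\qquad a_5a_4=E(-1)a_2.
\end{gather*}
So \eqref{rel1} holds, and the two sides of \eqref{rel2} are
$\mat{x,w}{0,0,-y^{-1}}$ and $\mat{x,w}{0,0,-xw}$, which are equal.
Hence \eqref{pent} holds.

We have $a_4^{-1}a_2=\mat{y,1}{1,0,1}$ and $a_2a_5^{-1}=\mat{1,y}{0,1-y,1}$.
Write $\tilde f=f(y,w)$ and $\tilde C=C(y,w)$.
By \eqref{central}, \eqref{ev1} and \eqref{ev2},
\begin{align*}
f(a_1,a_5)&=\mat{f,1}{B,0,0},&
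f(a_4,a_3)&=\mat{1,\tilde f}{0,(1-y)\tilde C,0},\\
f(a_1,a_2)&=\mat{f,1}{B,0,B},&
f(a_2,a_3)&=\mat{1,\tilde f}{0,(1-y)\tilde C,\tilde C}.
\end{align*}
The upper left $2\times2$ block of $a_4$ and the lower right one of $a_5$ are
identity matrices, so both of these blocks of $f(a_4,a_5)$ are identity matrices.
The entries of $a_4$ and $a_5$ involve only $y$. Thus $f(a_4,a_5)=E(k(y))$ for
some $k\in\Lambda_1$. The corner of \eqref{pent} now reads
$B(1-y)\tilde C=\tilde C+k(y)+B$, that is,
$$
B+\tilde C+B(y-1)\tilde C=-k(y).
$$
Multiply by $y-1$ on the left, or on the right, and add $1$.
This gives \eqref{I} with $H(t)=1+(1-t)k(t)$.
\end{proof}

The second identity needs a preparation which does not involve $f$.
Put $\omega=yx-1$. For $g\in\hF$ define $M_g$ and $D_g$ in $\Lambda$ by
\begin{gather*}
g\bigl(\mat{x,x}{0,\omega,0},\mat{y,y}{1,0,0}\bigr)
=\mat{g,g}{B_g,\ \omega C_g,\ M_g},\\
D_g=(M_g-B_g\omega C_g)g^{-1}.
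\end{gather*}

\begin{lem}\label{universal}
For every $g\in\hF$,
$$
P'_g(1-yx)Q'_g=g-ygx+(1-y)(D_g-\overline{D_g})\,g\,(1-x).
$$
\end{lem}

\begin{proof}
By continuity it suffices to treat $g\in F_2$, and then we may compute in
$\Z[F_2]$. We have $D_x=D_y=0$ and $M_{gh}=gM_h+B_g\omega C_h+M_gh$.
With \eqref{fox} this gives
\begin{equation}\label{D}
D_{gh}=D_g+gD_hg^{-1}+\varepsilon,\qquad
\varepsilon=-gB_h\omega C_gg^{-1}=-gB_h(y-x^{-1})\overline{A_g}.
\end{equation}

By the theorem of Mal'cev and Neumann, $\Q[F_2]$ embeds in a division ring
\cite[\S14]{L}. We work in that ring, applying the bar only to elements of
$\Z[F_2]$. Put $c(u)=\frac12(1+u)(1-u)^{-1}$ and $J=c(x)+c(y)$. Then
\begin{equation}\label{J}
(1-y)J(1-x)=1-yx,\qquad (1-x)J(1-y)=1-xy.
\end{equation}
Let
$$
S_g=P_gJ\overline{P_g}-c(y)-g\,c(x)g^{-1}.
$$
As $P_x=1$ and $P_y=y$, we have $S_x=S_y=0$. Given $g$ and $h$, put
$U=-A_g(x-1)$ and $V=gB_h(y-1)$. Then $P_g=g+U$, $gP_h=g+V$ and $P_{gh}=g+U+V$.
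Expanding, we find
$$
S_{gh}=S_g+gS_hg^{-1}+VJ\overline U+UJ\overline V.
$$
By \eqref{J}, $(y-1)J(x^{-1}-1)=y-x^{-1}$ and $(x-1)J(y^{-1}-1)=x-y^{-1}$.
Hence $VJ\overline U=\varepsilon$ and $UJ\overline V=-\overline\varepsilon$.
Comparison with \eqref{D} shows that $g\mapsto S_g-D_g+\overline{D_g}$ is a
$1$-cocycle for the conjugation action. It vanishes at $x$ and $y$, so
$S_g=D_g-\overline{D_g}$ for all $g\in F_2$.

Multiply this equality by $1-y$ on the left and by $g(1-x)$ on the right.
By \eqref{PQ} and \eqref{J}, the term $P_gJ\overline{P_g}$ becomes
$P'_g(1-yx)Q'_g$. The term $c(y)+g\,c(x)g^{-1}$ becomes $g-ygx$.
\end{proof}

Define three elements of $\Lambda_1$ by
$$
b(t)=B(t,1),\qquad d(t)=b(t^{-1})-b(t),\qquad s(t)=1+t+2(1-t)d(t).
$$

\begin{lem}\label{second}
We have
\begin{equation}\label{II}
2P'(1-yx)Q'=s(y)\,f\cdot(1-x)+(1-y)\,f\,s(x).
\end{equation}
\end{lem}

\begin{proof}
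This time take
\begin{gather*}
a_1=\mat{x,1}{0,0,0},\quad a_2=E(1),\quad a_3=\mat{1,y}{0,0,0},\\
a_4=\mat{x,x}{0,\omega,0},\quad a_5=\mat{y,y}{1,0,0}.
\end{gather*}
The relations \eqref{rel1} are immediate. Further
$$
a_4a_5a_2^{-1}=\mat{xy,xy}{x,\omega y,-xy},\qquad
a_5a_4a_2^{-1}=\mat{yx,yx}{1,\omega,-1},
$$
so both sides of \eqref{rel2} equal $\mat{xyx,yxy}{x,\omega y,-xy}$.
Hence \eqref{pent} holds.

We have $a_5a_3^{-1}=\mat{y,1}{1,0,0}$ and $a_1^{-1}a_4=\mat{1,x}{0,\omega,0}$.
By \eqref{central}, \eqref{ev1} and \eqref{ev2},
\begin{align*}
f(a_1,a_5)&=\mat{f,1}{B,0,0},& f(a_4,a_3)&=\mat{1,f}{0,\omega C,0},\\
f(a_1,a_2)&=E(b(x)),& f(a_2,a_3)&=E(C(1,y)).
\end{align*}
The corner of \eqref{pent} is therefore $B\omega C=C(1,y)f+M_f+f\,b(x)$.
By \eqref{fox} and \eqref{sym}, $C(1,y)=\overline{A(1,y)}=-b(y^{-1})$. Thus
\begin{equation}\label{coaction}
D_f=b(y^{-1})-f\,b(x)f^{-1}.
\end{equation}
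It follows that $(D_f-\overline{D_f})f=d(y)f+f\,d(x)$.
Insert this in Lemma \ref{universal} and use
$2(f-yfx)=(1+y)f\cdot(1-x)+(1-y)f\cdot(1+x)$.
\end{proof}

\begin{rem}
The following picture motivates the computations but is not used in any proof.
Regard $f$ as a pro-finite path from $0$ to $1$ in
$\mathbf P^1\setminus\{0,1,\infty\}$, and $\mathcal M_{0,5}$ as the space of pairs
of distinct points of this curve. The diagonal entries of our matrices follow the
two points, and the corner records the crossings of their trajectories. Equation
\eqref{I} says that the path meets its rotated copy from $1$ to $\infty$ only at
$1$. Equation \eqref{II} says that it meets itself only at its ends. What remains
to be shown is that three such paths bound a triangle.
\end{rem}

\section{Proof of Theorem \ref{main}}\label{proof of main}
We first construct $\lambda$ from the commutative specializations of \eqref{I}
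and \eqref{II}, and then return to $\Lambda$.

For $\nu\in\hZ$ put $[\nu]_t=A_{x^\nu}(t,1)\in\Lambda_1$. This depends
continuously on $\nu$ and equals $1+t+\dots+t^{\nu-1}$ for a positive integer
$\nu$. Hence
$$
(1-t)[\nu]_t=1-t^\nu,\qquad[\nu]_1=\nu_l,\qquad
[\nu\nu']_t=[\nu]_t[\nu']_{t^\nu}.
$$
In particular $[\nu]_t$ is a unit when $\nu\in\hZ^\times$.

\begin{lem}\label{lambda}
There is $\lambda\in\hZ^\times$ such that, with $m=\frac{\lambda-1}2$,
\begin{equation}\label{sH}
[\lambda]_t\,s(t)=\lambda_l(1+t^\lambda),\qquad
[\lambda]_t\,H(t)=\lambda_l\,t^m.
\end{equation}
In particular $H$ is a unit of $\Lambda_1$.
\end{lem}

\begin{proof}
Let $\mu\subset\overline{\Q}_l^\times$ be the group of roots of unity whose orders
involve only primes of $\Sigma$. It is infinite and divisible, and its
endomorphism ring is $\hZ$. Elements of $\Lambda_1$ and $\Lambda$ can be evaluated
on $\mu$ and $\mu^2$ respectively, and an element of $\Lambda_1$ is determined by
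its values. As functions on $\mu^2$ we have $f=1$, $P'=P$ and $Q'=Q$, and both $P$
and $Q$ are symmetric by \eqref{sym}. So \eqref{I} gives
\begin{equation}\label{Iab}
P(\alpha,\beta)Q(\beta,\gamma)=Q(\alpha,\beta)P(\beta,\gamma)=H(\beta)
\qquad(\alpha\beta\gamma=1).
\end{equation}
For $\alpha\neq1$ put
$$
\rho(\alpha)=\frac{s(\alpha)}{1-\alpha}=\frac{1+\alpha}{1-\alpha}+2d(\alpha).
$$
This function is odd: $\rho(\alpha^{-1})=-\rho(\alpha)$. Equation \eqref{II} gives
\begin{equation}\label{IIab}
\rho(\alpha)+\rho(\beta)=2P(\alpha,\beta)Q(\alpha,\beta)
\frac{1-\alpha\beta}{(1-\alpha)(1-\beta)}\qquad(\alpha,\beta\neq1).
\end{equation}

\emph{Step 1: an addition law.}
Let $\alpha\beta\gamma=1$ with $\alpha,\beta,\gamma\ne1$.
By \eqref{Iab} and \eqref{IIab},
$$
\bigl(\rho(\alpha)+\rho(\beta)\bigr)\bigl(\rho(\beta)+\rho(\gamma)\bigr)
=\frac{4\beta H(\beta)^2}{(1-\beta)^2}.
$$
Equivalently,
$$
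\rho(\beta)^2-\frac{4\beta H(\beta)^2}{(1-\beta)^2}
=-\rho(\alpha)\rho(\beta)-\rho(\beta)\rho(\gamma)-\rho(\gamma)\rho(\alpha).
$$
The right side is symmetric in $\alpha,\beta,\gamma$. So the function on the left
takes the same value at any two elements of $\mu\setminus\{1\}$ whose product is
not $1$. As $\mu$ is infinite, it is a constant, which we write as $\kappa^2$ with
$\kappa\in\overline\Q_l$. We obtain
\begin{align}
\rho(\alpha)^2-\kappa^2&=\frac{4\alpha H(\alpha)^2}{(1-\alpha)^2}
&&(\alpha\ne1),\label{square}\\
\rho(\alpha\beta)\bigl(\rho(\alpha)+\rho(\beta)\bigr)
&=\rho(\alpha)\rho(\beta)+\kappa^2
&&(\alpha,\beta,\alpha\beta\ne1).\label{add}
\end{align}

\emph{Step 2: non-degeneracy.}
Suppose that $\kappa=0$. If $\alpha$ has order $l$, then $H(\alpha)$ is congruent
to $H(1)=1$ modulo the maximal ideal of $\Z_l[\alpha]$, so $\rho(\alpha)\ne0$ by
\eqref{square}. For such an $\alpha$, \eqref{add} gives
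$1/\rho(\alpha^j)=j/\rho(\alpha)$ for $1\leqslant j\leqslant l-1$. For $j=l-1$
this contradicts oddness, since the characteristic is $0$. Hence $\kappa\neq0$.

Next suppose that $\rho(\alpha)=\pm\kappa$ for some $\alpha$ of order $n>1$. Then
\eqref{add} gives $\rho(\alpha^j)=\rho(\alpha)$ for $1\leqslant j\leqslant n-1$,
and $j=n-1$ again contradicts oddness. Hence $\rho$ never takes the values
$\pm\kappa$.

\emph{Step 3: construction of $\lambda$.}
Define $\chi\colon\mu\to\overline\Q_l^\times$ by $\chi(1)=1$ and
$$
\chi(\alpha)=\frac{\rho(\alpha)-\kappa}{\rho(\alpha)+\kappa}\qquad(\alpha\neq1).
$$
For either sign, \eqref{add} can be written as
$$
\bigl(\rho(\alpha\beta)\pm\kappa\bigr)\bigl(\rho(\alpha)+\rho(\beta)\bigr)
=\bigl(\rho(\alpha)\pm\kappa\bigr)\bigl(\rho(\beta)\pm\kappa\bigr),
$$
and the right side is non-zero. Together with oddness, this shows that $\chi$ is a
homomorphism. It is injective because $\kappa\ne0$. Hence
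$\chi(\alpha)=\alpha^\lambda$ for some $\lambda\in\hZ^\times$, and
\begin{equation}\label{cot}
\rho(\alpha)=\kappa\,\frac{1+\alpha^\lambda}{1-\alpha^\lambda}
\qquad(\alpha\neq1).
\end{equation}
So $[\lambda]_ts(t)-\kappa(1+t^\lambda)$ vanishes on $\mu\setminus\{1\}$. On roots
of unity of $l$-power order it is given by a power series in $t-1$ with bounded
coefficients in $\Q_l(\kappa)$. This series has infinitely many zeros in the open
unit disc, so it is $0$ by the Weierstrass preparation theorem. Thus the
expression also vanishes at $t=1$. As $s(1)=2$, we get $\kappa=\lambda_l$ and the
first formula of \eqref{sH}.

\emph{Step 4: the function $H$.}
Applying \eqref{Iab} to the three cyclic rotations of $\alpha,\beta,\gamma$ gives
$$
H(\alpha)H(\beta)=P(\alpha,\beta)Q(\alpha,\beta)H(\gamma)
\qquad(\alpha\beta\gamma=1).
$$
Given $\gamma\ne1$, choose $\alpha=\beta\in\mu$ with $\alpha^2=\gamma^{-1}$.
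By \eqref{IIab}, \eqref{square} and \eqref{cot},
$$
P(\alpha,\alpha)Q(\alpha,\alpha)
=\kappa\,\frac{(1+\alpha^\lambda)(1-\alpha)^2}{(1-\alpha^\lambda)(1-\alpha^2)}\ne0,
\qquad
H(\alpha)^2=\kappa^2\alpha^{2m}\frac{(1-\alpha)^2}{(1-\alpha^\lambda)^2}.
$$
Therefore
$$
H(\gamma)=\kappa\,\alpha^{2m}\frac{1-\alpha^2}{1-\alpha^{2\lambda}}
=\kappa\,\gamma^m\frac{1-\gamma}{1-\gamma^\lambda}.
$$
This is the second formula of \eqref{sH} at $t=\gamma$. It holds at $t=1$ because
$H(1)=1$.
\end{proof}

We keep this $\lambda$ and $m$ for the rest of the section.

\begin{lem}\label{hexagon}
The elements $P,P',Q,Q'$ are units of $\Lambda$. Both $(\lambda,f)$ and
$(-\lambda,f)$ satisfy \eqref{GT3}.
\end{lem}

\begin{proof}
The automorphism $x\mapsto y$, $y\mapsto w$ of $\hF$ sends $w$ to $x$.
So \eqref{I} remains true when $x,y,w$ are permuted cyclically. In particular
\begin{equation}\label{three}
\begin{gathered}
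P'(x,y)Q(y,w)=H(y),\qquad P(w,x)Q'(x,y)=H(x),\\
P'(y,w)Q(w,x)=H(w).
\end{gathered}
\end{equation}
Since $\Lambda$ is an inverse limit of finite rings, one-sided inverses in it are
two-sided. As $H$ is a unit, all the factors in \eqref{three} are units, and the
first assertion follows.

By \eqref{PQ}, the last equation of \eqref{three}, and \eqref{sH},
\begin{align*}
Q(w,x)^{-1}(1-w)P(y,w)^{-1}&=Q(w,x)^{-1}P'(y,w)^{-1}(1-w)\\
&=H(w)^{-1}(1-w)=\lambda_l^{-1}(w^{-m}-w^{m+1}).
\end{align*}
Apply the bar. We have $\overline P=Qf^{-1}$ and $\overline Q=f^{-1}P$ by
\eqref{PQ}, and $w^{-1}=yx$. Using \eqref{GT2} we get
$$
Q(y,w)^{-1}(1-yx)P(w,x)^{-1}=\lambda_l^{-1}f(w,y)\,(w^m-w^{-m-1})\,f(x,w).
$$
Multiply by $[\lambda]_yH(y)=\lambda_ly^m$ on the left and by
$H(x)[\lambda]_x=\lambda_lx^m$ on the right. The first two equations of
\eqref{three} give
$$
[\lambda]_y\,P'(1-yx)Q'\,[\lambda]_x
=\lambda_l\,y^mf(w,y)\,(w^m-w^{-m-1})\,f(x,w)x^m.
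$$
On the other hand, \eqref{II} and \eqref{sH} give
\begin{align*}
2[\lambda]_y\,P'(1-yx)Q'\,[\lambda]_x
&=\lambda_l(1+y^\lambda)f\cdot(1-x^\lambda)
+\lambda_l(1-y^\lambda)f\cdot(1+x^\lambda)\\
&=2\lambda_l\,(f-y^\lambda fx^\lambda).
\end{align*}
The $\Z_l$-module $\Lambda$ is torsion-free, so
$$
y^mf(w,y)w^mf(x,w)x^m-y^mf(w,y)w^{-m-1}f(x,w)x^m=f-y^\lambda fx^\lambda.
$$
All four terms are elements of $\hF$, and the two on the right have different
abelianizations. By linear independence of group elements, the positive terms
agree and so do the negative terms. Since $m-\lambda=-m-1$, this means that
$$
f(y,x)y^nf(w,y)w^nf(x,w)x^n=1\qquad\text{for $n=m$ and $n=-m-1$.}
$$
The automorphism $x\mapsto x$, $y\mapsto z$ sends $w$ to $y$, and it turns these
two equations into \eqref{GT3} for $\lambda$ and $-\lambda$.
\end{proof}

The next argument is a pro-finite form of Birman's Jacobian criterion \cite{Bi}.

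\begin{lem}\label{auto}
The endomorphism $x\mapsto x^\lambda$, $y\mapsto f^{-1}y^\lambda f$ of $\hF$ is an
automorphism. The same holds with $-\lambda$ in place of $\lambda$.
\end{lem}

\begin{proof}
Put $y'=f^{-1}yf$. Then $B_{y'}=f^{-1}(1+(y-1)B)=f^{-1}P'$ is a unit.
The first formula of \eqref{fox} for $g=y'$ therefore shows that
$$
y-1\in\Lambda(x-1)+\Lambda(y'-1).
$$
Let $U$ be an open subgroup of $\hF$ containing $x$ and $y'$. In the
$\Lambda$-module $\Z_l[\hF/U]$, the trivial coset is killed by $x-1$ and $y'-1$,
hence by $y-1$. So $y\in U$ and $U=\hF$. Thus $x$ and $y'$ generate $\hF$
topologically, and so do their $\pm\lambda$-th powers because $\lambda$ is a unit.
A surjective endomorphism of a finitely generated pro-finite group is bijective.
\end{proof}

\begin{lem}\label{unique}
If $n\in\hZ$ satisfies $f(z,x)z^nf(y,z)y^nf(x,y)x^n=1$, then $n=m$ or $n=-m-1$.
\end{lem}

\begin{proof}
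Put
$$
X=x^\lambda,\qquad Y=x^{-m}f^{-1}y^\lambda fx^m,\qquad
Z=f(z,x)z^\lambda f(z,x)^{-1}.
$$
Any $n\in\hZ$ can be written as $m+\lambda\nu$ with $\nu\in\hZ$. Using \eqref{GT3}
for $\lambda$, we find
$$
f(z,x)z^nf(y,z)y^nf(x,y)x^n=Z^\nu Y^\nu X^\nu.
$$
By Lemma \ref{hexagon} this is $1$ for $\nu=-1$, so $Z=(XY)^{-1}$. The hypothesis
thus reads $(XY)^\nu=Y^\nu X^\nu$. By Lemma \ref{auto}, followed by conjugation by
$x^{-m}$, there is an automorphism sending $x,y$ to $X,Y$. Hence
$(xy)^\nu=y^\nu x^\nu$. Applying $A$ gives $[\nu]_{xy}=y^\nu[\nu]_x$.
Put $x=1$, $y=t$ and multiply by $1-t$:
$$
1-t^\nu=\nu_l\,(t^\nu-t^{\nu+1}).
$$
By linear independence of group elements, $t^\nu$ or $t^{\nu+1}$ must be $1$.
So $\nu=0$ or $\nu=-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{five}, \ref{hexagon} and \ref{unique}, only the formula for
$\lambda^2$ is left. On $[\hF,\hF]$ the map $g\mapsto B_g(t,1)$ is a continuous
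homomorphism. It sends $xyx^{-1}y^{-1}$ to $t-1$, and it turns conjugation by $h$
into multiplication by $h(t,1)$. Hence
$b(t)\equiv c_2(f)_l\,(t-1)$ modulo $(t-1)^2$.
Map $\Lambda_1$ to $\Z_l[[t-1]]$ and substitute $t=e^T\in\Q_l[[T]]$.
The first formula of \eqref{sH} becomes
$$
\frac{1+e^T}{1-e^T}+2d(e^T)=\lambda_l\,\frac{1+e^{\lambda_lT}}{1-e^{\lambda_lT}}.
$$
The coefficient of $T$ gives $-\frac16-4c_2(f)_l=-\frac16\lambda_l^2$, that is,
$\lambda_l^2=24c_2(f)_l+1$. By Lemma \ref{unique} the set $\{\lambda,-\lambda\}$
does not depend on the prime $l\in\Sigma$ which we fixed. So the formula holds at
every prime of $\Sigma$.
\end{proof}

\section{Proof of Theorem \ref{group}}\label{proof of group}
We now pass from a single solution to the monoid, and then list some
consequences.

\begin{proof}[Proof of Theorem \ref{group}]
The first assertion is Lemma \ref{auto}. Let $\sigma=(\lambda,f)\in\GTm$. By
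Theorem \ref{main}, $\lambda$ is one of the two units attached to $f$, so
$\phi\colon x\mapsto x^\lambda$, $y\mapsto f^{-1}y^\lambda f$ is an automorphism.
By \eqref{product},
$$
(\lambda_1,f_1)\circ\sigma=(\lambda_1\lambda,\ f\cdot\phi(f_1)).
$$
Hence right multiplication by any element of $\GTm$ is injective, and the identity
is the only idempotent. The monoid $\GTm$ is closed in $\hZ\times\hF$ and its
product is continuous. So the closure of $\{\sigma,\sigma^2,\dots\}$ is a
non-empty compact Hausdorff semigroup, and it contains an idempotent, which must
be the identity. This closure is contained in each of the closed sets
$\sigma\circ\GTm$ and $\GTm\circ\sigma$. Therefore $\sigma$ is invertible.
The last assertion now follows from Theorem \ref{main}.
\end{proof}

\begin{rem}
In the pro-finite case, $\GTm$ is the monoid of object-fixing endomorphisms of the
pro-finite completion of the operad of parenthesized braids (see
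\cite[\S7]{BHR}). By Theorem \ref{group} all these endomorphisms are
automorphisms.
\end{rem}

Take for $\mathcal C$ the class of $l$-groups, and then form the product over all
$l$. This sharpens \cite[Corollaries 12 and 13]{F10} as follows.

\begin{cor}
If an element $f$ of the free pro-$l$ group on $x,y$ satisfies \eqref{GT5} in the
pro-$l$ completion of $K_4$, then $24c_2(f)+1$ is the square of a unit
$\lambda\in\Z_l^\times$, and $(\lambda,f)$ lies in the pro-$l$
Grothendieck-Teichm\"uller group. A pro-nilpotent solution of \eqref{GT5}
satisfies \eqref{GT3} and \eqref{GT2} for some $\lambda\in\prod_l\Z_l^\times$,
which is unique up to one sign at each prime.
\end{cor}

As recalled in the introduction, the implication can fail inside a fixed finite
quotient \cite{DLL}. It becomes true if the pentagon equation is imposed in a
sufficiently large quotient.

\begin{cor}
For every open normal subgroup $N$ of $\hF$ there is an open normal subgroup $N'$
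of $\hK$ with the following property. If $f\in\hF$ satisfies \eqref{GT5} modulo
$N'$, then it satisfies \eqref{GT3} and \eqref{GT2} modulo $N$ for some
$\lambda\in\hZ^\times$.
\end{cor}

\begin{proof}
After shrinking $N$ we may assume that it is characteristic. Let $\mathcal S$ be
the set of solutions of \eqref{GT5}, and $\mathcal S(N')$ the set of solutions
modulo $N'$. The sets $\mathcal S(N')$ form a filtered family of closed sets with
intersection $\mathcal S$. By compactness, one of them is contained in the open
set $\mathcal S\cdot N$. So each of its elements is congruent modulo $N$ to an
exact solution, to which Theorem \ref{main} applies. The substitutions in
\eqref{GT3} and \eqref{GT2} are automorphisms of $\hF$, so they preserve
congruences modulo $N$.
\end{proof}

\end{document}
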